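\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assume}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\e}{\varepsilon}

\title{On the focusing of convex holes in porous medium flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the filling of an initially dry convex body by porous medium flow, when its surface is kept at constant density. For every exponent $m>1$ and every dimension $n\ge2$, we prove that the dry region is strictly convex at all positive times and disappears at a single point. More precisely, the square root of the arrival time of the front is concave, with Hessian locally bounded away from zero. Hence the hole contains a ball of radius of order $T-t$ and lies in one of radius of order $\sqrt{T-t}$, where $T$ is the focusing time. We also show that $\sqrt T$ satisfies the Brunn--Minkowski inequality, with equality only for homothetic bodies. The results hold for convex filtration laws with finite speed of propagation. We work with a dual Bellman equation, and we need no regularity of the body or of the free boundary.
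\end{abstract}

\maketitle

\section{Introduction}

A gas governed by the porous medium equation $\rho_t=\Delta\rho^m$, $m>1$, advances with finite speed. An empty region surrounded by gas therefore survives for a while, shrinks, and closes at a finite time $T$. The description of this process is known as the \emph{focusing problem} (see \cite{V}). Radial holes are well understood: Aronson and Graveleau \cite{AG} construct self-similar focusing solutions, and Angenent and Aronson \cite{AA95} prove that these describe radial focusing.

Much less is known without radial symmetry. Self-similar holes with discrete symmetry are constructed in \cite{AA01}. Other shapes have been examined by computation and formal asymptotics (see, e.g., \cite{AABL}, \cite{BAA}, and \cite{McC}, which treats rectangular wounds in cell biology). In particular, \cite{AABL} predicts that an elongated planar hole closes at one point, with axes of orders $T-t$ and $\sqrt{T-t}$.

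These studies raise two questions that precede any asymptotic analysis. First, does a convex hole remain convex, or can it develop a neck and split? Second, does it close at one point, or can two sides meet along a whole segment, as they nearly do in a long rectangle? Apart from radial and self-similar solutions, we have found no published answer to either question.

The existing convexity theory for the porous medium equation concerns the opposite geometry, in which the gas occupies a convex set. There, concavity of the square root of the pressure is preserved \cite{DHL}, while other concavity properties, and the convexity of the support, can be lost (see \cite{CW}, \cite{IS10}, \cite{ST}; see also \cite{Yu}). That approach is not suited to holes, since the root of the pressure is concave, not convex, across a moving front. Results on convex holes are available for elliptic and quasi-static models, such as dead cores \cite{FP} and planar Hele-Shaw bubbles \cite{EE}.

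Some uniformity of the data is necessary, because the front moves with the local pressure gradient and uneven data can dent it at once. We consider the uniform configuration: a bounded convex body $\Omega$ is initially dry, and its surface is held at constant density. In this setting we answer both questions. If $\tau(x)$ is the time at which the gas reaches $x$, then
\[
\sqrt\tau\ \text{ is concave in }\Omega,\qquad\text{and locally}\quad D^2\sqrt\tau\le-cI\quad\text{with }c>0.
\]
It follows that the hole is strictly convex, closes at one point, and has size between the two scales found in \cite{AABL} (Theorems \ref{main} and \ref{hole}). Moreover, $\sqrt T$ is concave under Minkowski addition of bodies, and strictly so up to homotheties (Theorem \ref{BM}).

\subsection{Overview of the analysis}

The main difficulty is that the equation degenerates exactly where information is needed, and that the front is singular at the focusing time. We proceed in three steps.

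\textbf{Step 1.} Integration in time leads to the dual porous medium equation (cf.\ \cite{BHV}). The Legendre transform of the nonlinearity turns it into a Bellman equation for a function $u$, that is, into a family of linear inequalities with constant coefficients. The hole becomes the set $\{u=t\}$.

\textbf{Step 2.} We study $u$. Ishige and Salani \cite{IS14,IS16} show that solutions of $u_t=\Delta u+1$ with zero data have a square root that is concave in $(x,\sqrt t)$, building on \cite{ALL}, \cite{Bor} and \cite{Ken}; see \cite{ILS} for fully nonlinear equations. Their argument applies to each of our linear inequalities. We reproduce it, since we need its equality case. It yields the concavity of $\sqrt u$.

We then bound from below the smallest eigenvalue $\mu$ of the negative Hessian. In the wet region, $\mu>0$ follows from a constant rank argument in the tradition of \cite{CF} and \cite{KL}, in the viscosity form of \cite{BIS}. This says nothing at the front, where the Hessian degenerates. The central new estimate is that $\mu\ge c\rho^m$ near every point of the front, including the focusing point. The barrier is built from the generators of scalings and translations, which are used in \cite{CVW} for first-order estimates.

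\textbf{Step 3.} We return to the arrival time. The level surfaces of $u/t$ approximate the graph of $\tau$, and the estimate on $\mu$ is exactly what keeps them uniformly curved.

\subsection{Plan of the paper}
Section \ref{s2} states the problem, and Section \ref{s3} derives the Bellman equation. Section \ref{s4} contains the concavity estimates. The main theorems are in Section \ref{s5}, and Section \ref{s6} discusses their scope. Two longer proofs are postponed to Appendix \ref{app}.

\section{Setting and problem formulation}\label{s2}

\subsection{Setting}
Let $n\ge2$, and let $\Omega\subset\R^n$ be nonempty, bounded, open and convex. We write $R$ for its diameter and $d(x):=\operatorname{dist}(x,\partial\Omega)$. Consider
\begin{equation}\label{pme}
\rho_t=\Delta\varphi(\rho)\ \text{ in }\Omega\times(0,\infty),\qquad
\rho=1\ \text{ on }\partial\Omega\times(0,\infty),\qquad \rho(\cdot,0)=0 .
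\end{equation}

\begin{assume}\label{ass}
The function $\varphi\in C^1([0,1])\cap C^\infty((0,1])$ is convex, with $\varphi(0)=0$, $\varphi(1)=1$, $\varphi'>0$ on $(0,1]$, and $\int_0^1\varphi'(\sigma)\,d\sigma/\sigma<\infty$.
\end{assume}

This assumption is in force throughout, and we set $A:=\varphi'(1)$. It holds for $\varphi(\rho)=\rho^m$ with any $m>1$.

We use the following classical facts; see \cite{V}, and \cite{Sacks} for continuity.
\begin{itemize}
\item[(F1)] For $\e\in(0,1)$, problem \eqref{pme} with initial value $\e$ is uniformly parabolic. Its solution $\rho_\e$ is smooth in $\Omega\times(0,\infty)$, where $\e\le\rho_\e<1$. It takes its data continuously away from $\partial\Omega\times\{0\}$, and it is nondecreasing in $t$ and in $\e$.
\item[(F2)] The weak solution of \eqref{pme} is $\rho=\lim_{\e\downarrow0}\rho_\e$. It is continuous in $\Omega\times(0,\infty)$ and smooth where it is positive.
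\item[(F3)] Propagation has finite speed: for every $x\in\Omega$, one has $\rho(x,t)=0$ for all small $t$.
\end{itemize}
The integral condition in Assumption \ref{ass} is needed only for (F3).

\subsection{The focusing problem}
Define the \emph{arrival time} and the \emph{focusing time} by
\[
\tau(x):=\sup\{t>0:\rho(x,t)=0\},\qquad T=T(\Omega):=\sup_\Omega\tau .
\]
By (F3), $\tau>0$. By monotonicity and continuity of $\rho$, the \emph{hole} and the \emph{wet region} are
\[
H_t:=\{x\in\Omega:\rho(x,t)=0\}=\{\tau\ge t\},\qquad \W:=\{\rho>0\}=\{(x,t):t>\tau(x)\}.
\]
Our aim is to determine the shape of $H_t$ for $0<t\le T$. We write $P:=\varphi(\rho)$, so that $0\le P<1$ in $\Omega\times(0,\infty)$.

\section{From the filtration equation to a Bellman equation}\label{s3}

Introduce the dual functions
\[
W(x,t):=\int_0^tP(x,\theta)\,d\theta,\qquad u:=t-W,
\]
and define $W_\e,u_\e$ in the same way from $\rho_\e$. Since $P$ is nondecreasing in time,
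\begin{equation}\label{holeu}
u(x,t)=t\iff t\le\tau(x),\qquad\text{and}\qquad \tau P\le tP-W\le tP\quad\text{in }\W .
\end{equation}
For $a\in[0,A]$, let
\[
\varphi^*(a):=\max_{0\le\sigma\le1}\{a\sigma-\varphi(\sigma)\},\qquad c_\e(a):=1+\varphi^*(a)-a\e .
\]

\begin{pro}\label{bell}
For $\e>0$, the function $u_\e$ is continuous on $\overline\Omega\times[0,\infty)$ and vanishes on the parabolic boundary. In $\Omega\times(0,\infty)$ it is smooth, $u_\e>0$, $\partial_tu_\e>0$, and
\begin{equation}\label{lin}
\partial_tu_\e-a\Delta u_\e\le c_\e(a)\qquad\text{for every }a\in[0,A],
\end{equation}
with equality at $(x,t)$ for $a=\varphi'(\rho_\e(x,t))$. The function $u$ is smooth in $\W$, where it satisfies \eqref{lin} with $\e=0$, with equality for $a=\varphi'(\rho)$.
\end{pro}

\begin{proof}
Continuity follows by dominated convergence, and $\partial_tu_\e=1-\varphi(\rho_\e)>0$. Integrating the equation in time gives $\Delta W_\e=\rho_\e-\e$ and $\Delta W=\rho$ in distributions. Elliptic regularity and the formulas for the time derivatives give the asserted smoothness. Finally,
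\[
\partial_tu_\e-a\Delta u_\e=1+a\rho_\e-\varphi(\rho_\e)-a\e ,
\]
so \eqref{lin} is Young's inequality. The equality case follows from the convexity of $\varphi$.
\end{proof}

Thus $u_\e$ solves the Bellman equation
\begin{equation}\label{hjb}
g_t=\min_{0\le a\le A}\{a\Delta g+c_\e(a)\}.
\end{equation}

\begin{remark}
Formally, $u$ is the value of a control problem. A diffusion is run with a chosen variance rate $2a$, at cost $c_0(a)$ per unit time, until it leaves $\Omega$ or the horizon $t$ expires. The choice $a=0$ stops the motion and has cost rate $1$. The hole is the region where it is optimal to stop at once. We do not use this interpretation in the proofs.
\end{remark}

\begin{lemma}\label{comp}
Let $f$ be an upper semicontinuous viscosity subsolution of all the inequalities \eqref{lin} in an open set, and let $g$ be a smooth solution of \eqref{hjb} there. Then, for $\delta>0$, the function $f-g-\delta t$ has no local maximum.
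\end{lemma}

\begin{proof}
At such a point, choose $a$ optimal in \eqref{hjb}. This gives $c_\e(a)+\delta\le c_\e(a)$.
\end{proof}

\begin{pro}\label{bounds}
In $\Omega\times(0,\infty)$ one has $0<u_\e\le u\le2\sqrt{At}\,d(x)$. The function $u$ extends continuously by zero to the parabolic boundary, and $u_\e\to u$ locally uniformly on $\overline\Omega\times[0,\infty)$. Moreover,
\begin{equation}\label{dist}
\tau\le4Ad^2,\qquad\text{and}\qquad P(x,t)\le\tfrac12\ \Longrightarrow\ \sqrt t\le4\sqrt A\,d(x).
\end{equation}
\end{pro}

\begin{proof}
Let $\delta(x)$ be the distance to a supporting hyperplane of $\Omega$. The function
\[
h(x,t):=A\int_0^t\operatorname{erf}\Big(\frac{\delta(x)}{2\sqrt{A\theta}}\Big)d\theta
\]
solves $h_t-A\Delta h=A$, and $0\le h\le2\sqrt{At}\,\delta$. Since $c_\e(A)\le A$, the maximum principle gives $u_\e\le h$. Choosing the nearest supporting hyperplane proves the bound. With (F2) this gives the continuity of $u$, and Dini's theorem gives the convergence. For \eqref{dist}, use that $u=t$ when $t\le\tau$, and that $u\ge t/2$ when $P\le1/2$.
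\end{proof}

\section{Study of the dual problem}\label{s4}

\subsection{Concavity of the dual function}
Write $X=(x,s)$ and $w(x,s):=\sqrt{u(x,s^2)}$. In these variables, \eqref{lin} reads
\begin{equation}\label{linw}
2a\,w^2\Delta w\ge \frac{w^2w_s}{s}-\big(c_\e(a)+2a|\nabla w|^2\big)w .
\end{equation}
Suppose that $\Omega=\lambda_1\Omega_1+\lambda_2\Omega_2$, where the $\Omega_i$ are bounded, open and convex, $\lambda_i>0$, and $\lambda_1+\lambda_2=1$. An index $i$ marks the objects attached to $\Omega_i$. Define
\begin{equation}\label{conv}
w^\sharp(X):=\max\Big\{\sum_i\lambda_iw_i(X_i):\ X_i\in\overline\Omega_i\times[0,\infty),\ \sum_i\lambda_iX_i=X\Big\},
\end{equation}
and $u^\sharp(x,t):=w^\sharp(x,\sqrt t)^2$. This is the parabolic Minkowski convolution of \cite{IS16}.

\begin{pro}\label{mink}
For every $a\in[0,A]$, one has $u^\sharp_t-a\Delta u^\sharp\le c_0(a)$ in $\Omega\times(0,\infty)$ in the viscosity sense. Moreover, $u^\sharp\le u$.
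\end{pro}

\begin{proof}
Both claims are stable under locally uniform convergence. It therefore suffices to prove them for the functions built from $\rho_\e$, with $c_\e$ in place of $c_0$. We omit the index $\e$ on these functions.

The function $w^\sharp$ is upper semicontinuous and positive in the interior. Let a smooth $\psi$ touch it from above at an interior point $X$. Take optimal $X_i=(x_i,s_i)$ in \eqref{conv}, and let $I:=\{i:w_i(X_i)>0\}$. The points $X_i$ with $i\in I$ are interior, and they locally maximize
\begin{equation}\label{max}
\sum_i\lambda_iw_i(X_i)-\psi\Big(\sum_i\lambda_iX_i\Big).
\end{equation}
Hence $Dw_i(X_i)=D\psi(X)=:(p,q)$ for $i\in I$, with $q>0$.

Displace each $x_i$, $i\in I$, by $h\,w_i(X_i)e_j$. This displaces $x$ by $h\,\psi(X)e_j$. Sum the second-order conditions over $j$, and put $k:=c_\e(a)+2a|p|^2$. We obtain
\begin{equation}\label{chain}
2a\psi^2\Delta\psi\ \ge\ 2a\sum_{i\in I}\lambda_iw_i^2\Delta w_i\ \ge\ q\sum_{i\in I}\lambda_i\frac{w_i^2}{s_i}-k\psi\ \ge\ q\frac{\psi^2}{s}-k\psi .
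\end{equation}
The second inequality is \eqref{linw}. The third follows from the Cauchy--Schwarz inequality and $\sum_{i\in I}\lambda_is_i\le s$. Thus $\psi$ satisfies \eqref{linw} at $X$, which is the first claim.

If $X$ lies on the parabolic boundary, then so do $X_1$ and $X_2$. Hence $u^\sharp$ vanishes there. Also $u^\sharp\le C\sqrt t$, by Proposition \ref{bounds}. If $u^\sharp>u$ somewhere, then $u^\sharp-u-\delta t$ would have an interior maximum for small $\delta>0$, contrary to Lemma \ref{comp}.
\end{proof}

\begin{corollary}\label{concave}
For $x_i\in\Omega_i$ one has
\begin{equation}\label{taubm}
\sqrt{\tau(\lambda_1x_1+\lambda_2x_2)}\ge\lambda_1\sqrt{\tau_1(x_1)}+\lambda_2\sqrt{\tau_2(x_2)} .
\end{equation}
For every $\Omega$, the functions $w$ and $\sqrt\tau$ are concave, and $H_t$ is a compact convex subset of $\Omega$ for $t>0$.
\end{corollary}

\begin{proof}
By \eqref{holeu}, $w(x,s)\le s$, with equality exactly when $s\le\sqrt{\tau(x)}$. Taking $s_i=\sqrt{\tau_i(x_i)}$ in $w^\sharp\le w$ gives \eqref{taubm}. Concavity is the case $\Omega_1=\Omega_2=\Omega$. Compactness follows from the continuity of $\tau$ and \eqref{dist}.
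\end{proof}

\subsection{Preliminary properties in the wet region}
From now on $a:=\varphi'(\rho)$, and
\[
L:=\partial_t-a\Delta
\]
is the linearized operator. It is locally uniformly parabolic in $\W$.

\begin{lemma}\label{smp}
For $t>0$, the set $\Omega\setminus H_t$ is connected. Let $f\ge0$ be continuous in $\W$ and satisfy $Lf+C|\nabla f|+Cf\ge0$ in the viscosity sense, with $C$ locally bounded. If $f$ vanishes at $(x_0,t_0)\in\W$, then it vanishes in $\W\cap\{t\le t_0\}$.
\end{lemma}

\begin{proof}
We may assume that $H_t\ne\emptyset$. By convexity, any point of $\Omega\setminus H_t$ can be moved radially away from a point of $H_t$ into a thin shell along $\partial\Omega$. Such a shell is connected because $n\ge2$.

By the strong maximum principle (see \cite{DL} for viscosity supersolutions), zeros of $f$ propagate through connected time slices of $\W$ and backwards along vertical segments in $\W$. If $(x,t)\in\W$ and $t\le t_0$, then $\{x\}\times[t,t_0]\subset\W$. The claim follows.
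\end{proof}

We shall also use the projective variables
\[
z=(y,r):=\frac{(x,1)}{\sqrt t}\ \in\ \Sigma:=\{(y,r):r>0,\ y/r\in\Omega\},\qquad
v(z):=\sqrt{\frac ut}=r\,w\Big(\frac yr,\frac1r\Big).
\]
We identify $(x,t)$ with $z$, and write $Dv$, $D^2v$ for derivatives in $z$. The function $v$ is concave on the cone $\Sigma$, being a restriction of the perspective of $w$. Moreover, $0<v\le1$ and $\W=\{v<1\}$. By Proposition \ref{bounds}, $v$ tends to zero at every point of $\partial\Sigma$. Since $t\partial_t=-\frac12z\cdot D$, in $\W$ we have
\begin{equation}\label{zDv}
v(v-z\cdot Dv)=u_t=1-P,\qquad v\,z\cdot Dv=P-\frac Wt\in(0,P].
\end{equation}

For $b\in\overline\Omega$, the parabolic scalings with center $b$ are generated by
\[
Z_b:=2tP-2W+(x-b)\cdot\nabla W .
\]

\begin{lemma}\label{Z}
In $\W$ one has $LP=LZ_b=0$ and $Z_b=2\sqrt t\,v\,(b,1)\cdot Dv>0$. Moreover,
\begin{equation}\label{grad}
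|\nabla W|\le\frac{2tP}{d},\qquad Z_b\le\frac{4Rt}{d}\,P .
\end{equation}
\end{lemma}

\begin{proof}
Since $W_t=P$ and $\Delta W=\rho$, we have $P_t=a\Delta P$ and
\[
\partial_tZ_b=2tP_t+(x-b)\cdot\nabla P,\qquad \Delta Z_b=2t\rho_t+(x-b)\cdot\nabla\rho .
\]
Hence $LP=LZ_b=0$.

Along the ray $z+\theta(b,1)$ one has $dx/d\theta=\sqrt t\,(b-x)$ and $dt/d\theta=-2t^{3/2}$. Differentiating $v^2=1-W/t$ gives the formula for $Z_b$. The ray stays in $\Sigma$ for $\theta\ge0$, and a positive concave function on a half-line is nondecreasing. Thus $Z_b\ge0$ for all $b\in\overline\Omega$. The choice $b=x+d(x)\nabla W/|\nabla W|$ gives the first bound in \eqref{grad}, and the second follows from it.

Suppose that $Z_b$ vanishes at a wet point with $r=r_0$. By Lemma \ref{smp}, it vanishes in $\W\cap\{r\ge r_0\}$. So $v$ is constant on every ray of direction $(b,1)$ starting in this set. Choose $x'\in\partial\Omega$ with $(x'+b)/2\in\Omega$. For $x\in\Omega$ near $x'$ we get
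\[
v\big(r_0(x+b),2r_0\big)=v(r_0x,r_0).
\]
As $x\to x'$, the right side tends to zero and the left side has a positive limit. This is a contradiction.
\end{proof}

\subsection{A lower bound for the Hessian}
Let $\mu\ge0$ be the smallest eigenvalue of $-D^2v$. It is continuous in $\W$. In the next result it is essential that $K$ may meet the free boundary, and that the gradient term carries the factor $aP$.

\begin{pro}\label{eig}
For every compact $K\subset\Omega\times(0,\infty)$ there is $C>0$ with the following property. Let a smooth function $\psi(x,t)$ touch $\mu$ from below at a point of $K\cap\W$, and let $\zeta$ be a unit eigenvector of $-D^2v$ for $\mu$ at that point. Then, at that point,
\begin{equation}\label{eigineq}
L\psi+C\,aP|\nabla\psi|+C\psi\ \ge\ \frac{1-P}{t\,v^3}\,(\zeta\cdot Dv)^2 .
\end{equation}
\end{pro}

\begin{proof}
See Appendix \ref{appeig}.
\end{proof}

\begin{pro}\label{pos}
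One has $\mu>0$ and $D^2w<0$ in $\W$.
\end{pro}

\begin{proof}
For $\eta=(\eta_x,\eta_s)$ one has $D^2w(\eta,\eta)=r\,D^2v(\zeta,\zeta)$ with $\zeta=(\eta_x,0)-\eta_sz$. So the two claims are equivalent.

Suppose that $\mu$ vanishes somewhere in $\W$. By Proposition \ref{eig} and Lemma \ref{smp}, it vanishes in $\W\cap\{r>r_0\}$ for some $r_0$. Fix $z_0$ in this set. Since $P<1$, the choice $\psi=0$ in \eqref{eigineq} shows that every null vector of $D^2v(z_0)$ is orthogonal to $Dv(z_0)$.

Let $\pi$ be the affine function tangent to $v$ at $z_0$, and let $F:=\{z\in\Sigma:v=\pi\}$. This set is convex. For $z\in F$, the vector $z-z_0$ is a null vector of $D^2v(z_0)$. Hence $v\equiv v(z_0)\in(0,1)$ on $F$. It follows that $F\subset\W$ and that $F$ is closed in $\R^{n+1}$. If $F$ were unbounded, it would contain a ray from $z_0$ of direction $(b,1)$, with $b\in\overline\Omega$. This contradicts $Z_b>0$. So $F$ is compact.

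Put $g(z):=|z|^2+Mr$, with $M$ so large that all maximizers of $g$ over $F$ have $r>r_0$. Let $U\subset\W$ be a compact neighborhood of $F$, and let $z_\delta$ maximize $v-\pi+\delta g$ over $U$. As $\delta\downarrow0$, every limit point of $z_\delta$ lies in $F$ and maximizes $g$ there. Hence, for small $\delta$, the point $z_\delta$ is interior to $U$ and has $r>r_0$. Then $D^2v(z_\delta)\le-2\delta I$, contradicting $\mu(z_\delta)=0$.
\end{proof}

We can now carry this positivity up to the free boundary.

\begin{theorem}\label{key}
Let $\bar x\in\Omega$ and $\bar t:=\tau(\bar x)$. There are $c>0$ and a neighborhood $U$ of $(\bar x,\bar t)$ such that
\[
\mu\ge cP\qquad\text{in }U\cap\W .
\]
\end{theorem}

\begin{proof}
Choose $\underline t\in(0,\bar t)$ with $16R\sqrt{A\underline t}\le\bar t/2$, and set
\begin{equation}\label{Q}
Q:=\{(x,t):t\ge\underline t,\ P(x,t)\le\tfrac12\}.
\end{equation}
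By \eqref{dist} and (F2), $Q$ is a compact subset of $\Omega\times(0,\infty)$, and
\begin{equation}\label{bottom}
4Rt/d\le\bar t/2\qquad\text{on }Q\cap\{t=\underline t\}.
\end{equation}
Let $C$ be given by Proposition \ref{eig} for $K=Q$. Then $\tilde\mu:=e^{Ct}\mu$ satisfies
\begin{equation}\label{super}
L\tilde\mu+C\,aP|\nabla\tilde\mu|\ge0
\end{equation}
in the viscosity sense at the points of $Q\cap\W$.

With $Z:=Z_{\bar x}$, define the barrier
\[
\beta:=Z-\Big(\bar t+\frac t8\Big)P+Z^2+P^2,
\]
and put $Y:=(|\nabla Z|^2+|\nabla P|^2)^{1/2}$. By Lemma \ref{Z}, in $Q\cap\W$ we have
\[
|\beta|\le C_1P,\qquad|\nabla\beta|\le C_1Y,\qquad L\beta=-2aY^2-\frac P8 .
\]
Since $a\le A$, Young's inequality gives $L\beta+C\,aP|\nabla\beta|\le C_2P^2-P/8$. At wet points of $Q$ with $t=\underline t$, \eqref{grad} and \eqref{bottom} give $\beta\le-\bar tP/2+C_3P^2$. We can therefore fix $\eta\in(0,1/2)$ such that, on $Q_\eta:=Q\cap\{0<P\le\eta\}$,
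\begin{equation}\label{sub}
L\beta+C\,aP|\nabla\beta|<0,\qquad\text{and}\qquad\beta\le0\ \text{ if }t=\underline t .
\end{equation}

The set $Q\cap\{P=\eta\}$ is a compact subset of $\W$. By Proposition \ref{pos}, there is $\delta>0$ such that $\delta\beta\le\tilde\mu$ on it. We claim that $\delta\beta\le\tilde\mu$ in all of $Q_\eta$. Otherwise $\delta\beta-\tilde\mu$ has a positive supremum $M$ there. It is attained, because $\delta\beta-\tilde\mu\le\delta C_1P$ keeps maximizing sequences away from the hole. A maximum point has $0<P<\eta$ and $t>\underline t$, so it is interior to $Q_\eta$. There $\delta\beta-M$ touches $\tilde\mu$ from below, and \eqref{super} contradicts \eqref{sub}. This proves the claim.

Finally, \eqref{holeu} and \eqref{grad} give
\[
\frac ZP\ge2\tau(x)-\frac{2t|x-\bar x|}{d(x)} .
\]
Near $(\bar x,\bar t)$, the right side exceeds $3\bar t/2$, we have $t\le2\bar t$, and the wet points belong to $Q_\eta$. At these points $\tilde\mu\ge\delta\beta\ge\delta\bar tP/4$.
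\end{proof}

\section{The hole in terms of the primal variables}\label{s5}

We now translate Theorem \ref{key} into a statement about the arrival time.

\begin{theorem}\label{main}
The function $\sqrt\tau$ is concave in $\Omega$. Every $\bar x\in\Omega$ is the center of a ball on which $\sqrt\tau+c|x|^2$ is concave for some $c>0$. For no $\alpha>1/2$ is $\tau^\alpha$ concave in $\Omega$.
\end{theorem}

\begin{proof}
Concavity is part of Corollary \ref{concave}. For fixed $x$, the ratio $w(x,s)/s$ decreases from $1$ to $0$ on $(\sqrt{\tau(x)},\infty)$, with negative derivative, by \eqref{zDv} and Proposition \ref{bounds}. So for $\ell\in(0,1)$ the equation $w(x,s)=\ell s$ defines a smooth positive function $s=S_\ell(x)$. As $\ell\uparrow1$, we have $S_\ell\downarrow\sqrt\tau$, locally uniformly by Dini's theorem. Hence there is a small ball $B$ around $\bar x$ such that, for all $\ell$ close to $1$, the points $(x,S_\ell(x)^2)$ with $x\in B$ lie in the set $U\cap\W$ of Theorem \ref{key}.

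Fix $x\in B$ and a unit vector $e$. Put $S(h):=S_\ell(x+he)$ and $z(h):=(x+he,1)/S(h)$. Since $Sz$ is affine in $h$ and $v(z(h))=\ell$, we have
\[
S''z+2S'z'+Sz''=0,\qquad Dv\cdot z'=0,\qquad D^2v(z',z')+Dv\cdot z''=0 .
\]
Using \eqref{zDv} and Theorem \ref{key}, we find at $h=0$
\[
S''=\frac{S\,D^2v(z',z')}{z\cdot Dv}\le-\ell S\,\frac\mu P\,|z'|^2\le-c\,\ell S|z'|^2 .
\]
Writing $z'=(y',r')$, one has $y'-xr'=e/S$. Therefore $|z'|\ge1/(S(1+|x|))$. Thus $D^2S_\ell\le-c'I$ on $B$, with $c'>0$ independent of $\ell$ near $1$. Letting $\ell\uparrow1$ proves the second claim.

If $\tau^\alpha$ were concave, then $\tau^\alpha\ge c\,d$ on a segment joining an interior point to $\partial\Omega$. By \eqref{dist}, this forces $\alpha\le1/2$.
\end{proof}

\begin{theorem}\label{hole}
For $0<t<T$, the hole $H_t$ is a strictly convex body. At time $T$ it consists of a single point $x_*$. Moreover, there is $C>0$ such that, for $0<t\le T$,
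\[
x_*+\big(1-\sqrt{t/T}\big)(\Omega-x_*)\ \subset\ H_t\ \subset\ \big\{x:|x-x_*|\le C\sqrt{T-t}\big\}.
\]
\end{theorem}

\begin{proof}
The function $\sqrt\tau$ is strictly concave by Theorem \ref{main}, and it tends to zero at $\partial\Omega$. This gives the first two claims. The first inclusion follows from
\[
\sqrt{\tau(x_*+\theta(x-x_*))}\ge(1-\theta)\sqrt T,\qquad x\in\Omega,\ \theta\in[0,1].
\]
Theorem \ref{main} at the maximum point gives $\sqrt{\tau(x)}\le\sqrt T-c|x-x_*|^2$ near $x_*$. By concavity and the boundedness of $\Omega$, this holds in all of $\Omega$ with a smaller $c$. Hence $c|x-x_*|^2\le(T-t)/\sqrt T$ on $H_t$.
\end{proof}

Our last result is a counterpart, for the focusing time, of the Brunn--Minkowski inequality for torsional rigidity (see \cite{Bor}, and \cite{Col} for its equality case).

\begin{theorem}\label{BM}
Let $\Omega_1,\Omega_2$ be bounded, open and convex, and let $\lambda_1,\lambda_2>0$ with $\lambda_1+\lambda_2=1$. Then
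\[
\sqrt{T(\lambda_1\Omega_1+\lambda_2\Omega_2)}\ \ge\ \lambda_1\sqrt{T(\Omega_1)}+\lambda_2\sqrt{T(\Omega_2)} .
\]
Equality holds if and only if $\Omega_2=b+\theta\Omega_1$ for some $b\in\R^n$ and $\theta>0$.
\end{theorem}

\begin{proof}
The inequality is \eqref{taubm} at the two focusing points. By scaling, $T(b+\theta\Omega)=\theta^2T(\Omega)$, so homothetic bodies give equality. The converse is proved in Appendix \ref{appBM}.
\end{proof}

\section{Discussion and conclusions}\label{s6}

We have shown that a convex body, wetted uniformly from its surface, keeps a strictly convex dry core until the core vanishes at one point. The inner and outer bounds of Theorem \ref{hole} have the orders of the minor and major axes obtained formally in \cite{AABL}. We therefore expect both exponents to be optimal, although we have not proved this.

The convexity of $\varphi$ enters through the linear inequalities \eqref{lin}. They allow us to freeze the diffusivity before differentiating, so that no derivative of the degenerate coefficient appears. This is why the estimates reach the focusing point without any regularity theory for the front.

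The proofs rely on the constant Dirichlet datum and the empty initial state. They do not cover the Cauchy problem in which the gas initially fills the exterior of a convex set with constant density. Whether the hole stays convex in that case is not settled here.

\appendix
\section{Proofs from Sections 4 and 5}\label{app}

\subsection{Proof of Proposition \ref{eig}}\label{appeig}
Let $z_0$ be the touching point. We freeze the constants $a=\varphi'(\rho(z_0))\in(0,A]$ and $c=c_0(a)\in[1,A]$. In this proof $\nabla$ and $\Delta$ act on $y$, and
\[
\mathcal L:=-\tfrac12z\cdot D-a\Delta=t(\partial_t-a\Delta_x).
\]
On $K\cap\W$, the variable $z$ is bounded and $v$ is bounded below. From $v^2=1-W/t$, \eqref{holeu} and \eqref{grad}, we get
\begin{equation}\label{DvP}
|Dv|\le CP\qquad\text{on }K\cap\W .
\end{equation}
Moreover $\Delta(v^2)=-\rho$. Hence $n\mu\le-\Delta v=(\rho/2+|\nabla v|^2)/v$ is bounded there.

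Put $B:=a|\nabla v|^2+c/2$. Multiplying \eqref{lin} by $v/2$ gives
\[
G:=\tfrac12v^3+v^2\mathcal Lv-vB\le0\quad\text{in }\W,\qquad G(z_0)=0 .
\]
Let a prime denote the derivative in the constant direction $\zeta$, let $\xi$ be the $y$-component of $\zeta$, and set $N:=-v''$. At $z_0$ we have $N=\mu$ and $Dv'=-\mu\zeta$. Therefore
\begin{align*}
(\mathcal Lv)'&=-\tfrac12v'+\tfrac12\mu\,z\cdot\zeta-a\Delta v', &(\mathcal Lv)''&=\mu-\mathcal LN,\\
B'&=-2a\mu\,\xi\cdot\nabla v, & B''&=2a\mu^2|\xi|^2-2a\nabla v\cdot\nabla N .
\end{align*}
Since $G$ has a maximum at $z_0$, we obtain
\[
0\ge G''=(v')^2(v-z\cdot Dv)-2a(v')^2\Delta v-4avv'\Delta v'-v^2\mathcal LN+2av\nabla v\cdot\nabla N+\mu E .
\]
Here, after using $G(z_0)=0$,
\[
E=\tfrac12v^2-B+2vv'\,z\cdot\zeta+4av'\,\xi\cdot\nabla v-2av\mu|\xi|^2,
\]
which is bounded on $K\cap\W$. With $\kappa:=v'(z_0)/v(z_0)$ and \eqref{zDv}, this becomes
\begin{equation}\label{A2}
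\mathcal LN+4a\kappa\Delta v'+2a\kappa^2\Delta v\ \ge\ \kappa^2\frac{1-P}v+\frac{2a}v\nabla v\cdot\nabla N-C\mu .
\end{equation}

Next, the function $(z,\eta)\mapsto-D^2v(z)(\eta,\eta)-\psi(z)|\eta|^2$ is nonnegative near $(z_0,\zeta)$ and vanishes there. Hence $DN=D\psi$ at $z_0$. Its second derivatives along the lines $(z_0+he_j,\ \zeta+h\kappa e_j)$, $j=1,\dots,n$, are nonnegative. Their sum gives
\[
\Delta N-4\kappa\Delta v'-2\kappa^2\Delta v\ \ge\ \Delta\psi+4\kappa\,\xi\cdot\nabla\psi+2n\kappa^2\mu .
\]
Since $\mathcal L\psi=\mathcal LN+a(\Delta N-\Delta\psi)$ and $\mu=\psi\ge0$ at $z_0$, combining this with \eqref{A2} yields
\[
\mathcal L\psi\ \ge\ \kappa^2\frac{1-P}v+a\Big(4\kappa\xi+\frac{2\nabla v}v\Big)\cdot\nabla\psi-C\psi .
\]
By \eqref{DvP}, the vector in parentheses has length at most $CP$. Dividing by $t$ and returning to the variables $(x,t)$ gives \eqref{eigineq}. \qed

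\subsection{The equality case in Theorem \ref{BM}}\label{appBM}
Let $\Omega=\lambda_1\Omega_1+\lambda_2\Omega_2$, and assume equality. Let $\bar x$ be the corresponding combination of the two focusing points, and let $\bar t:=T(\Omega)$. Then $u^\sharp(\bar x,\bar t)=\bar t=\tau(\bar x)$.

The function $f:=u-u^\sharp$ is continuous in $\Omega\times(0,\infty)$, since $w^\sharp$ is concave. By Propositions \ref{bell} and \ref{mink}, $f\ge0$, and $Lf\ge0$ in $\W$ in the viscosity sense.

\emph{Step 1: $f$ vanishes somewhere in $\W$.}
Suppose not, and take $\underline t$ and $Q$ as in \eqref{Q}. For $\theta\ge1$ close to $1$, define near $Q$
\[
\Lambda_\theta(x,t):=\Big(\bar x+\theta(x-\bar x),\ \frac{\bar t}2+\theta^2\Big(t-\frac{\bar t}2\Big)\Big),\qquad W^\theta:=\theta^{-2}\,W\circ\Lambda_\theta .
\]
Wherever $W^\theta>0$, one has $\partial_\theta W^\theta=\theta^{-3}(Z_{\bar x}-\bar tP)\circ\Lambda_\theta$. By \eqref{grad} and \eqref{bottom}, this is nonpositive on $Q\cap\{t=\underline t\}$ for $\theta$ near $1$. Hence $W^\theta\le W\le t-u^\sharp$ on that set.

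On the compact set $Q\cap\{P=1/2\}$, the function $f$ has a positive lower bound. So $W^\theta\le W+f=t-u^\sharp$ there too, for $\theta$ near $1$. These two sets cover $\partial Q$. We fix such a $\theta>1$.

The function $t-\theta^{-2}W_\e\circ\Lambda_\theta$ is a smooth solution of \eqref{hjb} near $Q$. Apply Lemma \ref{comp} to it and to the subsolution $u^\sharp_\e$ from the proof of Proposition \ref{mink}. Letting $\delta\downarrow0$ and then $\e\downarrow0$, we obtain $W^\theta\le t-u^\sharp$ in all of $Q$. At $(\bar x,\bar t)$ this says that $W(\bar x,(1+\theta^2)\bar t/2)=0$, contradicting $\tau(\bar x)=\bar t$.

By Lemma \ref{smp}, there is now $s_0>0$ such that $w^\sharp=w$ at all wet points with $s<s_0$.

\emph{Step 2: the optimal decompositions.}
Fix such a point $X=(x,s)$, and take optimal $X_i$ in \eqref{conv}. We repeat the proof of Proposition \ref{mink} with $\e=0$, $\psi=w$ and $a=\varphi'(\rho(x,s^2))>0$.

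By concavity, $q=w_s\le w/s<1$. On the other hand, $\partial_sw_i=1$ at dry points. The first-order condition therefore shows that $X_i$ is wet for $i\in I$, so $w_i$ is smooth near $X_i$. Thus \eqref{chain} holds, and its two ends are equal. Equality in its last step leaves two cases: either
\begin{equation}\label{ratio}
I=\{1,2\}\quad\text{and}\quad \frac{w_1(X_1)}{s_1}=\frac{w_2(X_2)}{s_2}=\frac{w(X)}s,
\end{equation}
or one of the $s_i$ is zero.

Suppose that $s_2=0$, the other case being symmetric. Let $\tilde u$ be the dual function of $\Omega':=\lambda_1\Omega_1+\lambda_2x_2$. By scaling, $\tilde u\le u^\sharp\le u$, and $\tilde u=u$ at $(x,s^2)$. Near any wet point where $\tilde u=u$, both functions are smooth and $L(u-\tilde u)\ge0$. Hence their coincidence set at time $s^2$ is open in $\Omega\setminus H_{s^2}$, by the strong maximum principle. It is also closed there, because $u>0$ in $\Omega$ while $\tilde u=0$ on $\partial\Omega'$. By connectedness, $\Omega\setminus H_{s^2}\subset\Omega'$. Taking convex hulls gives $\Omega=\Omega'$, which is impossible since $\Omega$ has larger width. So \eqref{ratio} holds.

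\emph{Step 3: conclusion.}
By Proposition \ref{pos} and concavity, the relation
\begin{equation}\label{grads}
Dw_i(X_i)=Dw(X)
\end{equation}
determines $X_i$ as a smooth function of $X$. Put $\eta_i:=(s_i/s)(e_j,0)$. By \eqref{ratio}, equality in the first step of \eqref{chain} means that the Hessian form of \eqref{max} vanishes at $(\eta_1,\eta_2)$, for each $j$. This form is negative semidefinite, so $(\eta_1,\eta_2)$ lies in its kernel. That is,
\[
D^2w_i(X_i)\,\eta_i=D^2w(X)\,(e_j,0).
\]
Comparing with the derivative of \eqref{grads}, we get $\partial_{x_j}X_i=(s_i/s)(e_j,0)$.

Fix $s\in(0,s_0)$. On the connected set $\Omega\setminus H_{s^2}$, it follows that $s_i$ is constant and that $x_i=b_i+(s_i/s)x$ for some $b_i\in\R^n$. As $x\to\partial\Omega$, \eqref{ratio} gives $w_i(X_i)\to0$. So this homothety maps $\partial\Omega$ into $\partial\Omega_i$. Since both sets are convex, it maps $\Omega$ onto $\Omega_i$. Hence $\Omega_1$ and $\Omega_2$ are homothetic. \qed

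\end{document}
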